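\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ra}{\mathit{Ra}}
\newcommand{\Prn}{\mathit{Pr}}
\newcommand{\V}{\mathcal V}
\newcommand{\bB}{\mathbf B}
\newcommand{\bb}{\mathbf b}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Convective dynamos in a spherical shell]{Existence of self-sustained convective dynamos in a rotating spherical shell}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the standard model of the geodynamo: the Boussinesq equations of magnetohydrodynamics in a rotating spherical shell with rigid walls and an insulating exterior. The fluid is driven only by spherically symmetric heating, and no magnetic field is imposed. We prove that this system has solutions whose magnetic energy is positive and constant for all time. They exist at every Prandtl number when the shell is thin, the rotation is slow and the fluid is a good conductor. We also prove that steady convection near onset amplifies a seed field exponentially for every small magnetic diffusivity $\eta$. Both results rest on a spectral theorem which gives eigenvalues with real part at least $c\eta^{1/3}$ for an open class of analytic axisymmetric flows. The proofs use no numerical computation.
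\end{abstract}

\maketitle

\section{Introduction}

The Earth's magnetic field is far older than its Ohmic decay time. The accepted explanation goes back to Larmor \cite{La}. Convection moves the conducting fluid of the core across the field, and the currents so induced regenerate the same field. The mathematical question is whether the governing equations have such solutions, with a velocity that is produced by buoyancy and feels the Lorentz force.

We work in the shell $D=\{1-d<|x|<1+d\}$, which rotates about $e_3$. Gravity is proportional to $-x$, and uniform heating maintains the conduction temperature $-|x|^2/2$. The velocity $u$, the temperature deviation $\theta$ and the magnetic field $B$ satisfy
\begin{align}
\Prn^{-1}(\partial_tu+u\cdot\nabla u)+\tau e_3\times u&=-\nabla P+\Delta u+\Ra\,\theta x+(\nabla\times B)\times B,\label{mom}\\
\partial_t\theta+u\cdot\nabla\theta&=\Delta\theta+u\cdot x,\label{heat}\\
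\partial_tB+u\cdot\nabla B-B\cdot\nabla u&=\eta\Delta B,\qquad \nabla\cdot u=\nabla\cdot B=0.\label{ind}
\end{align}
Here $\Ra$ and $\Prn$ are the Rayleigh and Prandtl numbers, $\tau$ is the rotation rate, and $\eta$ is the ratio of magnetic to thermal diffusivity. The walls are rigid, the heat flux through them is fixed, and the surroundings are electrical insulators:
\begin{equation}\label{bc}
u=0,\ \ \partial_n\theta=0\ \text{ on }\partial D;\qquad B\in H^1(\R^3),\quad \nabla\times B=0,\ \ \nabla\cdot B=0\ \text{ outside }\overline D .
\end{equation}

By Cowling's theorem \cite{Co}, no axisymmetric solution sustains a field. Backus \cite{Ba} and Herzenberg \cite{He} proved dynamo action in a ball for specially designed velocities, which do not solve \eqref{mom}. Convective dynamos were found by formal asymptotics in a plane layer \cite{CS} and in an annulus \cite{Bu}, and later by simulation in a shell \cite{GR}. The numerical benchmark \cite{Ch} is a solution that drifts rigidly in longitude. The rigorous results that we know of concern either prescribed velocities, as in \cite{CSV}, or mechanically driven ones, as in \cite{GVR}. We know of no earlier proof that \eqref{mom}--\eqref{bc} sustains a magnetic field for any choice of the parameters.

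The geodynamo problem is also posed in the work of Friedlander and Suen \cite{FS} on the reduced model of Moffatt and Loper \cite{ML}. They observed that with positive viscosity the momentum balance is a constitutive law that gains two derivatives, and they found unstable eigenvalues about a stratified state. That model has an imposed field and zero magnetic Reynolds number, so self-excitation cannot occur in it. Our system has no imposed field and includes the induction equation. The similar smoothing of the Stokes system allows us to solve for $(u,\theta)$ in terms of $B$ near the onset of convection, at an arbitrarily large magnetic Reynolds number. It then remains to show that the marginal convective mode amplifies magnetic fields.

The mechanism of amplification is that of Ponomarenko \cite{Po}. Its asymptotic theory for smooth flows in a cylinder is due to Gilbert \cite{Gi} and to Ruzmaikin, Sokoloff and Shukurov \cite{RSS}. Gilbert and Ponty \cite{GP} extended it formally to general stream surfaces, and axisymmetric flows in a ball were studied numerically in \cite{DJ}. The closest rigorous result is that of Navarro-Fern\'andez and Villringer \cite{NV}, who proved spectral instability for smooth helical flows with circular symmetry. In that case the eigenvalue problem is a system of ordinary differential equations.

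For a convection cell the variables do not separate. Moreover, near the edge of the cell the field is stretched much faster than the expected growth rate $\eta^{1/3}$. Since the operator is far from normal, an approximate eigenfunction inside the cell does not imply a true one. We overcome this by a complex deformation near the edge, in the manner of Aguilar--Combes \cite{AC} and Hunziker \cite{Hu}; see \cite{GZ} for such deformations in a vanishing viscosity problem. The deformation leaves the spectrum unchanged. The no-slip condition lets us choose it so that it acts as a strong absorber.

Section 2 states the results, and Section 3 sets up the notation and the geometry of a cell. Section 4 proves the spectral theorem. Section 5 verifies its hypotheses for convection in a thin shell. Section 6 constructs the nonlinear solutions.

\section{Main results}

A \emph{rotating wave} is a solution whose value at time $t$ is its initial value rotated about $e_3$ through an angle proportional to $t$. Steady solutions are included.

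\begin{theorem}\label{T1}
There is $d_0>0$, and for each $d\in(0,d_0)$ there is $\tau_0>0$, such that the following holds for $0<\tau<\tau_0$ and $0<\Prn\le\infty$. There are positive constants $\Ra_c,\eta_0,\delta_0,C$ such that for every $\eta\in(0,\eta_0)$ and $\delta\in(0,\delta_0)$, the system \eqref{mom}--\eqref{bc} has a rotating wave solution, for some $\Ra$ with $|\Ra-\Ra_c|\le C(\eta+\delta^2)$, which satisfies
\begin{equation}\label{size}
\|u(t)\|_{H^1}+\|\theta(t)\|_{H^1}\le C\eta,\qquad C^{-1}\delta\sqrt\eta\le\|B(t)\|_{L^2}\le C\delta\sqrt\eta\qquad\text{for all }t\in\R .
\end{equation}
The solution is smooth in $D\times\R$.
\end{theorem}

Here $\Ra_c=\Ra_c(d,\tau)$ is the marginal Rayleigh number of the axisymmetric mode with one cell in each hemisphere. We call a steady flow $u$ a \emph{kinematic dynamo} if there is $\gamma>0$ such that, for every sufficiently small $\eta>0$, equation \eqref{ind} with the conditions on $B$ in \eqref{bc} has a solution $e^{\lambda t}B(x)\neq0$ with
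\begin{equation}\label{rate}
\Re\lambda\ge\gamma\eta^{1/3}.
\end{equation}

\begin{theorem}\label{T2}
Let $d,\tau,\Prn$ be as in Theorem \ref{T1}. A branch of steady axisymmetric solutions $(u_\epsilon,\theta_\epsilon,0)$ of \eqref{mom}--\eqref{bc} bifurcates from rest at $\Ra_c$. For every small $\epsilon>0$, the flow $u_\epsilon$ is a kinematic dynamo.
\end{theorem}

\begin{theorem}\label{T3}
Let $0<d<1$. Every flow in $D$ that satisfies conditions {\rm(H1)--(H3)} of Section 3 is a kinematic dynamo. The growing field can be taken symmetric about the equator, with azimuthal wave number $\lfloor\kappa\eta^{-1/3}\rfloor$ for a constant $\kappa>0$.
\end{theorem}

\begin{remark}
For fixed $\delta$ and small $\eta$, the magnetic energy in \eqref{size} is much larger than the kinetic energy. However, the parameters are not those of the Earth, whose core is thick and rotates rapidly. We do not prove that the waves are stable, and we give no lower bound for the part of the field outside $D$.
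\end{remark}

\section{Preliminaries}

We write $r=|x|=1+dy$ and $\mu=x_3/r$, and $\phi$ is the longitude. Let $Z=e_3\times x$ and $[X,Y]=X\cdot\nabla Y-Y\cdot\nabla X$. Let $\sigma$ be the reflection in the equatorial plane. A function is \emph{even} if $\theta\circ\sigma=\theta$, and a vector field is even if $B\circ\sigma=\sigma B$. A field has \emph{wave number} $m$ if $[Z,B]=imB$.

We denote by $u=M_\tau[F]$ the solution of
\[
-\Delta u+\tau e_3\times u+\nabla P=F,\qquad\nabla\cdot u=0,\qquad u|_{\partial D}=0 .
\]
This is the counterpart of the constitutive law in \cite{FS}. It is analytic in $\tau$, and regularity for the Stokes system gives
\begin{equation}\label{smooth}
\|M_\tau[F]\|_{H^{s+2}}\le C_s\|F\|_{H^s},\qquad s=-1,0,1,\dots
\end{equation}
We also use the following standard facts.
\begin{itemize}
\item Smooth solutions of analytic elliptic boundary value problems are analytic up to the boundary \cite[Chapter 6]{Mo}.
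\item For an analytic family of operators, a simple isolated eigenvalue is analytic in the parameters. With one parameter, an isolated eigenvalue of finite multiplicity splits into convergent Puiseux series \cite[Chapter VII]{Ka}.
\item For $\Lambda>0$ and real $q\ne0$, the operator $\Lambda\partial_s^2-iqs^2$ on its maximal domain in $L^2(\R)$ has compact resolvent. It has the eigenvalue $-\sqrt{i\Lambda q}$, with a Gaussian eigenfunction \cite{Da}.
\end{itemize}

\subsection*{The induction equation}
Let $\V$ be the space of fields in $H^1(\R^3)$ whose curl and divergence vanish outside $\overline D$, and let $\V_0$ be its divergence-free subspace. Outside $D$ such a field is a harmonic gradient determined by its trace. Hence $\|B\|_{L^2(\R^3)}\le C\|B\|_{H^{3/4}(D)}\le C\|\nabla B\|_{L^2(\R^3)}$, and the embedding $\V\subset L^2$ belongs to a Schatten class. The eigenvalue problem for \eqref{ind}, \eqref{bc} has the usual weak form: $B\in\V_0$ and
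\begin{equation}\label{weak}
\int_{\R^3}\bigl(\lambda B\cdot\overline{B'}+\eta\nabla B:\nabla\overline{B'}\bigr)+\int_D[u,B]\cdot\overline{B'}=0
\end{equation}
for all $B'\in\V_0$. The divergence constraint can be dropped.

\begin{lemma}\label{Ldiv}
Let $u$ be smooth and divergence-free, with $u|_{\partial D}=0$. If $\Re\lambda>0$ and $B\in\V$ satisfies \eqref{weak} for all $B'\in\V$, then $B\in\V_0$.
\end{lemma}

\begin{proof}
Extend $u$ by zero and put $\rho=\nabla\cdot B$. By the Lax--Milgram lemma there is $\chi\in\dot H^1(\R^3)$ with $\bar\lambda1_D\chi-\eta\Delta\chi-u\cdot\nabla\chi=\rho$. Then $B'=\nabla\chi\in\V$. Since $[u,B]=\rho u-\nabla\times(u\times B)$, this choice in \eqref{weak} gives $\int|\rho|^2=0$.
\end{proof}

\subsection*{Flows with one cell in each hemisphere}
Put $f_0=(1-y^2)^2$ and $g=\mu(1-\mu^2)$. A smooth, even, axisymmetric, divergence-free field that vanishes on $\partial D$ has the form
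\begin{equation}\label{form}
u=\nabla\psi\times\nabla\phi+wZ,\qquad\psi=f_0(y)g(\mu)E(y,\mu),
\end{equation}
with $E$ and $w$ smooth. Its meridional motion is $\dot r=-r^{-2}\partial_\mu\psi$, $\dot\mu=r^{-2}\partial_r\psi$. Our first condition is:
\begin{enumerate}
\item[(H1)] $u$ has the form \eqref{form} and is real analytic on $\overline D$, with $E>0$ on $\overline D$. In the rectangle $|y|<1$, $0<\mu<1$, the function $\psi$ has exactly one critical point, and it is nondegenerate.
\end{enumerate}
Put $I=\max\psi-\psi$. The level sets of $I$ in the cell $\{\psi>0\}$ are invariant tori around the \emph{core} circle $\{I=0\}$. For an axisymmetric function, $\av{\cdot}$ is its time average along an orbit. Let $2\pi/\Omega(I)$ be the period of the meridional motion, and let $W(I)=\av w$. Both $\Omega$ and $W$ are analytic on $[0,\max\psi)$.

The fields $\partial_\alpha=(u-WZ)/\Omega$ and $\partial_\beta=Z$ commute and have $2\pi$-periodic flows. They generate a smooth torus action on the cell, and
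\begin{equation}\label{aa}
u=\Omega(I)\partial_\alpha+W(I)\partial_\beta .
\end{equation}
We choose the angles so that $\beta-\phi$ is a smooth function of $(y,\mu)$, and $\alpha$ is the polar angle in smooth meridional coordinates $(p_1,p_2)$ with $I=(p_1^2+p_2^2)/2$. The remaining conditions are:
\begin{enumerate}
\item[(H2)] $\Omega'\ne0$ on $[0,\max\psi)$.
\item[(H3)] $W'\neq0$ and $W\Omega'\ne\Omega W'$ at $I=0$.
\end{enumerate}
The next lemma is where the no-slip condition is used.

\begin{lemma}\label{Ledge}
Assume {\rm(H1)}, and let $\nu_0\neq0$ be real. For some $\psi_1>0$ there is a smooth, even, axisymmetric field $Y_1$ on $\{x\in\overline D:|\psi|\le\psi_1\}$, vanishing on $\partial D$, such that
\begin{equation}\label{comm}
Y_1\cdot\nabla\psi=\psi,\qquad[Y_1,u]=A_1u+A_2Z,\qquad A_1=1-\nabla\cdot Y_1,\qquad A_1+A_2/\nu_0\ge\tfrac14 .
\end{equation}
On the tori with $0<\psi\le\psi_1$,
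\begin{equation}\label{avg}
\av{A_1}\Omega=-\psi\Omega',\qquad\av{A_1}W+\av{A_2}=-\psi W'.
\end{equation}
Moreover $\Omega\to0$ and $W\to0$ as $\psi\to0$.
\end{lemma}

\begin{proof}
The set $\{\psi=0\}$ consists of the walls, the axis and the equatorial plane. The field $Y_0=(1-y^2)(-y\partial_y+Kgg'\partial_\mu)$ is smooth on $\overline D$, and
\[
Y_0\cdot\nabla\log|\psi|=4y^2+K(1-y^2)g'^2+Y_0\cdot\nabla\log E .
\]
For large $K$ this is positive on $\{\psi=0\}$. Near that set, let $\widetilde Y$ be $Y_0$ divided by this function. Then $\widetilde Y\cdot\nabla\psi=\psi$, and $\nabla\cdot\widetilde Y=\frac12$ on $\partial D$. The flux form of $u_p=\nabla\psi\times\nabla\phi$ is $d\psi\wedge d\phi$, and its Lie derivative along $\widetilde Y$ gives $[\widetilde Y,u_p]=A_1u_p$ with $A_1=1-\nabla\cdot\widetilde Y$. Thus $[\widetilde Y,u]=A_1u+\widetilde A_2Z$, where $\widetilde A_2=\widetilde Y\cdot\nabla w-A_1w$. The function $k=A_1+\widetilde A_2/\nu_0$ equals $\frac12$ on $\partial D$.

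Let $X_t$ be the flow of $u$, and let $k_T=T^{-1}\int_0^Tk\circ X_t\,dt$. On the axis and on the equatorial plane, $\dot r\ne0$ away from the walls. So the orbits in $\{\psi=0\}$ spend a uniformly bounded time outside any neighbourhood of $\partial D$. Hence $k_T\to\frac12$ uniformly on $\{\psi=0\}$, and we can fix $T$ and $\psi_1$ with $k_T\ge\frac14$ for $|\psi|\le\psi_1$. The function
\[
H=\int_0^T(1-t/T)\bigl(k\circ X_t-\tfrac12\bigr)\,dt
\]
vanishes on $\partial D$ and satisfies $u\cdot\nabla H=k_T-k$. Therefore $Y_1=\widetilde Y-\nu_0HZ$ satisfies \eqref{comm}.

The field $Y_1+\psi\partial_I$ is tangent to the tori, so averaging the $\alpha$ and $\beta$ components of $[Y_1,u]$ gives \eqref{avg}. Finally, the argument used for $k$ shows that $\av w\to0$ and $\av{A_1}\to\frac12$ as $\psi\to0$. Since $\av{A_1}=d\log\Omega/d\log\psi$, we get $\Omega\to0$.
\end{proof}

\begin{remark}\label{Ropen}
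Among analytic flows \eqref{form}, the conditions (H1)--(H3) persist under $C^\infty$-small changes of $E$ and $w$. Indeed, for a fixed large $T$, the inequalities $Y_0\cdot\nabla\log|\psi|>0$ and $(A_1)_T>0$ persist on a fixed neighbourhood of $\{\psi=0\}$. They exclude critical points of $\psi$ and zeros of $\Omega'$ there, and the rest of the cell is compact. After a rescaling of time, the meridional motion in the variables $(y,\mu)$ depends smoothly on $d$ up to $d=0$. So (H1) and (H2) also persist under a perturbation from $d=0$.
\end{remark}

\section{Unstable eigenvalues of the induction equation when $\eta\to0$}

In this section $u$ satisfies (H1)--(H3). We first choose a resonant torus. We then deform the equation near the edge of the cell, and prove that bounded solutions of the deformed equation concentrate on finitely many tori. Define
\[
\varrho=-W'/\Omega',\qquad\nu=W+\varrho\Omega,\qquad\Pi=W''+\varrho\Omega'',
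\]
so that $\nu'=\varrho'\Omega=-\Omega\Pi/\Omega'$. On each torus put $\xi=\varrho\nabla\alpha+\nabla\beta$ and
\[
\Lambda=\av{|\nabla I|^2},\quad\Gamma_\alpha=\av{\nabla^2I(\partial_\alpha,\xi)},\quad\Gamma_\beta=\av{\nabla^2I(\partial_\beta,\xi)},\quad\Gamma=\Omega'\Gamma_\alpha+W'\Gamma_\beta .
\]

\begin{lemma}\label{Ltorus}
There is $I_0>0$ at which $4|\Gamma|>\Lambda|\Pi|$, and such that $\nu_0=\nu(I_0)$ is a regular value of $\nu$ different from $0$, $\nu(0)$ and $W(0)$.
\end{lemma}

\begin{proof}
On the core, $\nabla^2I=dp_1^2+dp_2^2$. Hence $\nabla^2I(\partial_\alpha,\nabla\alpha)=2I|\nabla\alpha|^2+O(I^{1/2})$, which is bounded below by a positive constant for small $I$. By axisymmetry, $(\nabla^2I)Z$ is parallel to $Z$ and has size $O(I^{1/2})$. Thus $\nabla^2I(\partial_\beta,\nabla\alpha)=0$, and both terms containing $\nabla\beta$ are $O(I^{1/2})$. Since $\Omega'\varrho=-W'\ne0$ at $I=0$, the quantity $|\Gamma|$ is bounded below as $I\to0$. On the other hand $\Lambda\Pi=O(I)$.

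If $\nu$ were constant, then $\varrho$ would be constant, and Lemma \ref{Ledge} would give $\nu\equiv0$. This contradicts (H3). So $\nu$ is a nonconstant analytic function, and the conditions on $\nu_0$ exclude only countably many $I_0$.
\end{proof}

We apply Lemma \ref{Ledge} with this $\nu_0$. By \eqref{avg}, $\av{\nu_0A_1+A_2}=\psi\Omega'(\nu-\nu_0)/\Omega$, so $\nu\ne\nu_0$ for $0<\psi\le\psi_1$. Hence $\nu-\nu_0$ has finitely many zeros $I_0,\dots,I_\ell$. They are positive and simple, and they lie in $\{\psi>\psi_1\}$. Fix $\kappa>0$ so small that, at $I_0$,
\begin{equation}\label{gamma}
2\gamma:=\sqrt{\kappa|\Gamma|}-\tfrac12\sqrt{\kappa\Lambda|\Pi|}-\kappa^2\av{|\xi|^2}>0 .
\end{equation}
We set
\[
h=\eta^{1/3},\quad m=\lfloor\kappa/h\rfloor,\quad n=\lfloor\varrho(I_0)m\rfloor,\quad\omega=n\Omega(I_0)+mW(I_0),\quad\lambda=-i\omega+h\zeta,
\]
where $\zeta$ ranges over a bounded set. Then $hm=\kappa+O(h)$ and $h\omega=\kappa\nu_0+O(h)$. Let $\V^m$ be the space of even fields in $\V$ with wave number $m$.

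\subsection*{The deformed equation}
Let $0\le\chi\le1$ be a smooth even function of $\psi$, supported in $|\psi|<\psi_1$ and equal to $1$ for $|\psi|\le\psi_1/2$. Define $L\in\R$ by $-\kappa\nu_0L=4(2+\|\nabla u\|_\infty)$, and put
\[
Y=L\chi Y_1,\qquad V=-\kappa L\chi\,(\nu_0A_1+A_2).
\]
By \eqref{comm}, $V\ge0$, and $V\ge2+\|\nabla u\|_\infty$ where $\chi=1$. Since $u\cdot\nabla\chi=0$, we have $[Y,u]=L\chi(A_1u+A_2Z)$. Extend $Y$ by zero outside $D$. For small $z\in\C$ put
\[
\Xi=\mathrm{id}+zY,\quad J=\det\nabla\Xi,\quad G=(\nabla\Xi)^{-1}(\nabla\Xi)^{-T},\quad u_z=(\nabla\Xi)^{-1}\,u\circ\Xi,
\]
using the holomorphic extension of $u$ near $\overline D$. On $\V^m$ define the form
\[
\mathfrak a_{z,\lambda}(B,B')=\int_{\R^3}J\bigl(\lambda B\cdot\overline{B'}+\eta\,G_{ij}\partial_iB\cdot\partial_j\overline{B'}\bigr)+\int_DJ\bigl(u_z\cdot\nabla B-(\nabla u\circ\Xi)B\bigr)\cdot\overline{B'} .
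\]
For $z=0$ this is the form in \eqref{weak}.

\begin{lemma}\label{Liso}
There is $z_0>0$, independent of $\eta$, such that for $|z|<z_0$ the form $\mathfrak a_{z,\lambda}$ is invertible if and only if $\mathfrak a_{0,\lambda}$ is invertible.
\end{lemma}

\begin{proof}
Choose $z_0$ so that the coefficients are holomorphic in $z$ and $J$, $JG$ are close to $1$ and to the identity. For a large $\lambda_1>0$, depending on $\eta$, the forms $\mathfrak a_{z,\lambda_1}$ are coercive. As operators from $\V^m$ to its antidual, we can write $\mathfrak a_{z,\lambda}=\mathfrak a_{z,\lambda_1}(1+(\lambda-\lambda_1)K_z)$, where $K_z$ is holomorphic with values in a Schatten class. For real $z$, the map $B\mapsto B\circ\Xi$ is an isomorphism of $\V^m$, and a change of variables shows that it conjugates $K_0$ to $K_z$. The regularized determinant of $1+(\lambda-\lambda_1)K_z$ is therefore constant for real $z$, and hence for $|z|<z_0$.
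\end{proof}

From now on $z=ih$. Given $\varphi\in C_c^\infty(\R;\C^3)$, let $F$ be the even field which in the upper cell equals
\[
F=h^{1/2}e^{i(n\alpha+m\beta)}\bigl(\varphi_1(s)\partial_\alpha+\varphi_2(s)\partial_\beta+h\varphi_3(s)\partial_I\bigr),\qquad s=(I-I_0)/h .
\]
For $\varepsilon\in[0,1]$ we consider the problem
\begin{equation}\label{def}
B\in\V^m,\qquad\mathfrak a_{ih,\lambda}(B,B')=\varepsilon\int F\cdot\overline{B'}\quad\text{for all }B'\in\V^m .
\end{equation}
On $D_+=D\cap\{x_3>0\}$ put $Q=h^{-1}B\cdot(\nabla I\circ\Xi)$ and $\bB=(B,Q)$.

Below, $O(h^k)$ stands for a matrix coefficient of that size in $C^1$. We have
\[
u_{ih}=(1+ihL\chi A_1)u+ihL\chi A_2Z+O(h^2),\qquad Z\cdot\nabla B=imB+e_3\times B,
\]
and
\[
\frac{\lambda-hmL\chi A_2}{1+ihL\chi A_1}=-i\omega+V+O(h).
\]
Dividing the differential form of \eqref{def} by $J(1+ihL\chi A_1)$, we obtain in $D$
\begin{equation}\label{EB}
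[u,B]+(V-i\omega)B=h^3\nabla\cdot(G_h\nabla B)+O(h^2)\nabla B+O(h)B+\varepsilon F,
\end{equation}
where $G_h=\mathrm{Id}+O(h)$. Next, since $u\cdot\nabla I=0$, every smooth field satisfies
\begin{equation}\label{id}
(\lambda+u\cdot\nabla-\eta\Delta)(B\cdot\nabla I)=\bigl(\lambda B+[u,B]-\eta\Delta B\bigr)\cdot\nabla I-2\eta\nabla^2I:\nabla B-\eta B\cdot\nabla\Delta I .
\end{equation}
This is an identity between differential operators with analytic coefficients. Its transform under $\Xi$ holds for real $z$, and so for $z=ih$. The same division gives
\begin{equation}\label{EQ}
u\cdot\nabla Q+(V-i\omega)Q=h^3\nabla\cdot(G_h\nabla Q)+O(h^2)\nabla\bB+O(h)\bB+\varepsilon h^{-1}F\cdot\nabla I .
\end{equation}
The forcing terms in \eqref{EB} and \eqref{EQ} are $O(h)$ in $L^2$.

\subsection*{The limit operators}
Put $P_k(I)=k\Omega+mW-\omega$ for $k\in\mathbb Z$. Let $k_j$ be an integer that minimizes $|P_k(I_j)|$. Then $k_0=n$ and $hk_j\to\kappa\varrho(I_j)$. On compact intervals of $I$,
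\begin{equation}\label{Pk}
P_k'=m(\nu_0-\nu)\Omega'/\Omega+O(1)\qquad\text{wherever }P_k=O(1).
\end{equation}
Hence any sequence $h\to0$ has a subsequence along which, for each $j$, the functions $h^{-1}P_{k_j}(I_j+hs)$ either tend to $\pm\infty$ or converge, locally uniformly in $s$. In the second case we call $j$ \emph{active}. The limit is then a real quadratic polynomial $q_j(s)$ with $q_j''=\kappa\Pi(I_j)\ne0$. The index $0$ is active. For active $j$ we define on $L^2(\R;\C^3)$
\[
\mathcal L_j=\Lambda\partial_s^2+2i\kappa\av{\nabla I\cdot\xi}\partial_s-\kappa^2\av{|\xi|^2}-iq_j(s)+
\begin{pmatrix}0&0&\Omega'\\0&0&W'\\-2i\kappa\Gamma_\alpha&-2i\kappa\Gamma_\beta&0\end{pmatrix},
\]
with all coefficients evaluated at $I_j$. This is the type of local problem that appears in the formal theory \cite{Gi,GP}.

A translation and a conjugation by $\exp(i\kappa\av{\nabla I\cdot\xi}s/\Lambda)$ reduce the scalar part to $\Lambda\partial_s^2-\frac i2\kappa\Pi s^2$ plus a constant, whose real part is at least $-\kappa^2\av{|\xi|^2}$. The matrix has the eigenvalues $0$ and $\pm\sqrt{-2i\kappa\Gamma}$. Thus each $\mathcal L_j$ has compact resolvent, and by \eqref{gamma},
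\begin{equation}\label{zeta0}
\mathcal L_0\text{ has an eigenvalue }\zeta_0\text{ with }\Re\zeta_0\ge2\gamma .
\end{equation}

\begin{lemma}\label{Lcomp}
Along such a subsequence, let $B$ solve \eqref{def} with $\zeta\to\zeta_*$, $\varepsilon\to\varepsilon_*$ and $\|\bB\|_{L^2(D_+)}\le C$. After a further extraction there are profiles $\bb^j\in L^2(\R;\C^3)$, for the active $j$, such that
\begin{equation}\label{limit}
(\zeta_*-\mathcal L_0)\bb^0=\varepsilon_*\varphi,\qquad(\zeta_*-\mathcal L_j)\bb^j=0\quad(j\neq0).
\end{equation}
If all the profiles vanish, then $\|\bB\|_{L^2(D_+)}\to0$.
\end{lemma}

\begin{proof}
Unmarked norms are $L^2$ norms. All cutoffs are functions of $\psi$, so they commute with $u\cdot\nabla$.

\smallskip\noindent{\bf Step 1: the edge of the cell.}
Let $\chi_1$ be an even cutoff that equals $1$ outside $D$ and for $|\psi|\le\psi_1/4$, and vanishes for $|\psi|\ge\psi_1/2$. Take $B'=\chi_1^2B\in\V^m$ in \eqref{def}, divide by the constant $1+ihL$, and take real parts.

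Where $\chi=1$ in $D$ we have $J=1+ihL(1-A_1)+O(h^2)$, and so $J/(1+ihL)=(1+ihLA_1)^{-1}+O(h^2)$. The coefficients there are therefore those of \eqref{EB}, up to errors of the same type. Outside $D$, the real part of $\lambda/(1+ihL)$ is $-\kappa\nu_0L+O(h)\ge2$. The transport term has zero real part, and $\chi_1F=0$. Using $V\ge2+\|\nabla u\|_\infty$, we get for small $h$
\[
\|\chi_1B\|^2+\tfrac12h^3\|\chi_1\nabla B\|^2\le Ch^2\|\chi_1\nabla B\|\,\|\chi_1B\|+Ch^3\|\chi_1\nabla B\|\,\|B\|_{L^2(D)} .
\]
Hence $\|\chi_1B\|\le Ch^{3/2}$, and
\begin{equation}\label{edge}
\|\chi_1\bB\|_{L^2(D_+)}\le Ch^{1/2}.
\end{equation}

\smallskip\noindent{\bf Step 2: a gradient bound.}
Let $\mathsf G$ be a smooth metric on the upper cell that is invariant under the torus action. By \eqref{aa}, its Lie derivative along $u$ satisfies, on compact sets,
\[
|(\mathrm{Lie}_u\mathsf G)(B,\overline B)|\le C|B\cdot\nabla I|\,|B|\le Ch|\bB|^2 .
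\]
Also $2\Re\mathsf G([u,B],\overline B)=u\cdot\nabla\bigl(\mathsf G(B,\overline B)\bigr)-(\mathrm{Lie}_u\mathsf G)(B,\overline B)$. Let $\chi_2$ be compactly supported in $\{\psi>0\}$ and equal to $1$ for $\psi\ge\psi_1/8$. Multiply \eqref{EB} by $\chi_2^2\mathsf G\overline B$ and \eqref{EQ} by $\chi_2^2\overline Q$, integrate, and add the real parts. This gives
\[
\|\chi_2\sqrt V\,\bB\|^2+h^3\|\chi_2\nabla\bB\|^2\le Ch+Ch^2\|\chi_2\nabla\bB\|.
\]
Therefore
\begin{equation}\label{grad}
h\|\chi_2\nabla\bB\|\le C,\qquad\|\chi_2V\bB\|\le Ch^{1/2}.
\end{equation}

\smallskip\noindent{\bf Step 3: the core.}
Let $\iota>0$ be small. On $\{I<2\iota\}$ we have $|\partial_\alpha|\le C\iota^{1/2}$ and, since $\nu_0\ne W(0)$, $h|mW-\omega|\ge c$. Multiply \eqref{EB} and \eqref{EQ} by $h\overline\bB$ times a cutoff to this set, use \eqref{aa}, and take imaginary parts. By \eqref{grad},
\begin{equation}\label{core}
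\limsup_{h\to0}\|\bB\|^2_{L^2(I<\iota)}\le C\iota^{1/2},
\end{equation}
with $C$ independent of $\iota$.

\smallskip\noindent{\bf Step 4: away from the tori $I_j$.}
Fix $\iota$, and work on $\{I\ge\iota/2,\ \psi\ge\psi_1/8\}$ in the coordinates $(I,\alpha,\beta)$. Constants may now depend on $\iota$. Write
\[
\bb=(B\cdot\nabla\alpha,\,B\cdot\nabla\beta,\,Q)=\sum_k\bb_k(I)e^{i(k\alpha+m\beta)} .
\]
Then $|\bb|$ is comparable to $|\bB|$. We have
\begin{equation}\label{shear}
[u,B]\cdot\nabla\alpha=u\cdot\nabla(B\cdot\nabla\alpha)-\Omega'B\cdot\nabla I,
\end{equation}
and the same formula holds for $\beta$, with $W'$ in place of $\Omega'$. So \eqref{EB}, \eqref{EQ} and \eqref{grad} give
\[
(u\cdot\nabla-i\omega)\bb=hR_0+h^2\nabla\cdot R_1-V\bb,\qquad\|R_0\|+\|R_1\|\le C .
\]
Let $S_k(I)$ be real Lipschitz functions that vanish at the ends of the interval. We pair this equation with $\sum_kS_k\bb_ke^{i(k\alpha+m\beta)}$ and obtain
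\begin{equation}\label{mult}
\Bigl|\sum_k\int S_kP_k|\bb_k|^2\,dI\Bigr|\le Ch\sup_{k,I}\bigl(|S_k|+h|S_k'|\bigr)+Ch^{1/2}\sup_{k,\ \psi\le\psi_1}|S_k| .
\end{equation}

We use a smoothed sign function, as in resolvent estimates for shear flows \cite{We}. Let $\rho=h+\min_j|I-I_j|$. By \eqref{Pk} and the simplicity of the zeros $I_j$, there is $K_0$ such that
\begin{equation}\label{slope}
c\le h\,|(P_k/\rho)'|\le C\qquad\text{wherever }|P_k|\le\rho\text{ and }\rho\ge K_0h .
\end{equation}
Let $K\ge4K_0$ and $0<\delta<\frac12$. Let $\chi_3\geq0$ be a cutoff supported in our region and in $\{\rho\ge Kh/2\}$, with $|\chi_3'|\le C/h$, which equals $1$ on
\[
\mathcal I=\{I\ge\iota,\ \psi\ge\psi_1/4,\ \rho\ge Kh\}.
\]
In \eqref{mult} take $S_k=\chi_3\rho^{-1}\max\bigl(-1,\min(1,P_k/(\delta\rho))\bigr)$. The result is
\[
\delta\sum_k\int_{\mathcal I\cap\{|P_k|\ge\delta\rho\}}|\bb_k|^2\,dI\le\frac C{\delta K}+Ch^{1/2}.
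\]
By \eqref{slope}, the set $\mathcal I\cap\{|P_k|<\delta\rho\}$ meets each interval of length $h$ in measure at most $C\delta h$. The Sobolev inequality on these intervals bounds its contribution by $C\delta\int(|\bb_k|^2+h^2|\bb_k'|^2)\,dI$. Summing over $k$, we find
\begin{equation}\label{tight}
\limsup_{h\to0}\|\bB\|^2_{L^2(\mathcal I)}\le C\delta+C\delta^{-2}K^{-1}.
\end{equation}

\smallskip\noindent{\bf Step 5: near the tori $I_j$.}
Fix $K$. For $|I-I_j|\le2Kh$ and $k\ne k_j$, formula \eqref{Pk} gives $|P_k|\ge\Omega(I_j)/4$ when $h$ is small. In \eqref{mult}, let $S_k$ be a cutoff to this interval times the sign of $P_k$. It follows that these harmonics tend to zero in $L^2(|I-I_j|\le Kh)$, in sum. If $j$ is not active, then $|P_{k_j}|/h\to\infty$ there, and the same holds for $k_j$.

If $j$ is active, then $h^{1/2}\bb_{k_j}(I_j+hs)$ is bounded in $H^1$ by \eqref{grad}. A subsequence converges in $L^2_{\rm loc}$ to some $\bb^j\in L^2(\R)$. Thus
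\[
h^{1/2}e^{-i(k_j\alpha+m\beta)}\bb\longrightarrow\bb^j(s)\qquad\text{in }L^2_{\rm loc}(ds\,d\alpha\,d\beta).
\]
Near $I_j$ we have $Y=0$, so that $\lambda B+[u,B]-h^3\Delta B=\varepsilon F$. We take the $\alpha$ and $\beta$ components of this equation, using \eqref{shear}, and we use \eqref{id} for $Q$. We divide the equations for $\bb$ by $h$, test with $e^{-i(k_j\alpha+m\beta)}$ times a function in $C_c^\infty(\R_s)$, and move all derivatives to the test function. In the limit, $h\nabla$ becomes $\nabla I\,\partial_s+i\kappa\xi$, and each coefficient is replaced by its average over the torus.

The only term that needs comment is $-2h\nabla^2I:\nabla B$ in the equation for $Q$. It contributes the last row of the matrix in $\mathcal L_j$. It contributes no derivative $\partial_s$, because
\[
\av{\nabla^2I(\partial_\alpha,\nabla I)}=\tfrac12\av{\partial_\alpha|\nabla I|^2}=0,
\]
and likewise for $\partial_\beta$. This proves \eqref{limit}.

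If all the profiles vanish, then $\bB\to0$ in $L^2(\rho\le Kh)$ for every $K$. We combine this with \eqref{edge}, \eqref{core} and \eqref{tight}, and let $K\to\infty$, $\delta\to0$ and $\iota\to0$, in that order.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T3}}]
Suppose that along a sequence $h\to0$ there is no even eigenfunction with wave number $m$ that satisfies \eqref{rate}. By Lemmas \ref{Ldiv} and \ref{Liso}, the form $\mathfrak a_{ih,\lambda}$ is then invertible for $\Re\zeta\ge\gamma$. Pass to a subsequence that defines the operators $\mathcal L_j$, and take $\zeta_0$ from \eqref{zeta0}. Choose a circle about $\zeta_0$, of radius less than $\gamma$, that avoids the spectra of all the $\mathcal L_j$. The range of $\zeta_0-\mathcal L_0$ is a closed proper subspace, so we can choose $\varphi\in C_c^\infty$ outside it.

Let $\bB_\zeta$ correspond to the solution of \eqref{def} with $\varepsilon=1$. It is holomorphic in $\zeta$ on the closed disc. Its norm on the circle stays bounded as $h\to0$. Otherwise we divide by the maximum of the norm and apply Lemma \ref{Lcomp} with $\varepsilon_*=0$ and $\zeta_*$ on the circle. All the profiles then vanish, although the norm equals one.

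By the maximum principle, $\bB_{\zeta_0}$ is bounded as well. Lemma \ref{Lcomp} now gives a solution of $(\zeta_0-\mathcal L_0)\bb^0=\varphi$, contrary to the choice of $\varphi$.
\end{proof}

\section{Non-magnetic case when $B=0$}

We now show that marginal convection in a thin shell satisfies (H1)--(H3). For $m\ge2$, let $X_m$ be the space of even functions in $H^1(D)$ that have mean zero and are invariant under rotation through $\pi/m$. Let $X_\infty$ be the subspace of axisymmetric functions. The steady linearization of \eqref{mom}, \eqref{heat} at rest is
\[
\theta=\Ra\,\mathcal K_\tau\theta,\qquad\mathcal K_\tau\theta=(-\Delta_N)^{-1}\bigl(x\cdot M_\tau[\theta x]\bigr),
\]
where $\Delta_N$ is the Neumann Laplacian. By \eqref{smooth}, $\mathcal K_\tau$ is compact. The operator $\mathcal K_0$ is self-adjoint for the Dirichlet inner product.

\begin{lemma}\label{Lonset}
For small $d$ and $|\tau|<\tau_0(d)$ there are $\Ra_c>0$ and $\Theta\in X_\infty$, analytic in $\tau$, such that $1/\Ra_c$ is an algebraically simple eigenvalue of $\mathcal K_\tau$ on every $X_m$, $2\le m\le\infty$, with eigenfunction $\Theta$. At $\tau=0$ the flow $U=\Ra_cM_\tau[\Theta x]$ has $w=0$ and $\psi=f(y)g(\mu)$, where
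\begin{equation}\label{f}
f=f_0(y)\,(1+dy/5)+O(d^2)\qquad\text{in }C^\infty[-1,1].
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau=0$. We separate variables as in \cite{Cha}, with $\theta=T(r)S_l$ and $x\cdot u=r^{-1}f(r)S_l$ for a spherical harmonic $S_l$ of degree $l\geq1$. The velocity is poloidal, and the equations are $\Delta^2(x\cdot u)=\Ra\,l(l+1)\theta$ and $-\Delta\theta=x\cdot u$. With $k^2=d^2l(l+1)$ and $R=d^4\Ra$ they become
\begin{equation}\label{ode}
(\partial_y^2-k^2r^{-2})^2f=R\,r\mathcal N(rf),\qquad f=f'=0\ \text{ at }y=\pm1 .
\end{equation}
Here $\mathcal N=k^2(k^2-\partial_yr^2\partial_y)^{-1}$, with Neumann conditions. This operator is analytic in $(d,k^2)$ near zero, and at $k=0$ it takes the mean value. Let $R(d,k^2)$ be the least eigenvalue of \eqref{ode}. At $d=k=0$ the problem has rank one, with $f=f_0$ and $R=45$. This is the classical value $720$ for a layer of unit depth; see \cite{CP}. Hence $R(d,k^2)$ is simple and analytic near zero.

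Let $d=0$, and let $\bar f$ be the mean of $f$. We split $f$ into its even and odd parts in $y$ and apply the Poincar\'e inequality twice to each. This gives
\[
\int f\mathcal Nf\le2\bar f^{\,2}+k^2\int(f-\bar f)(-\partial_y^2)_N^{-1}(f-\bar f)\le\frac1{45}\int f''^2+\frac{4k^2}{\pi^4}\int f'^2 .
\]
The left side of \eqref{ode} has the quadratic form $\int(f''^2+2k^2f'^2+k^4f^2)$. Since $\pi^4>90$ and $\mathcal N\le1$, it follows that $R(0,k^2)\ge45+ck^2$ for all $k$. In particular, $R$ is strictly increasing in $k^2$ in a neighbourhood of $(0,0)$. Comparison of the Rayleigh quotients gives $R(d,k^2)^{-1/2}=R(0,k^2)^{-1/2}+O(d)$, uniformly in $k$. So for small $d$, the least eigenvalue with $l=2$ lies strictly below all other eigenvalues with $l\ge2$.

The only harmonic of degree $1$ or $2$ in $X_m$ is $3\mu^2-1=-g'$. Hence the largest eigenvalue of $\mathcal K_0$ on $X_m$ is simple, with a spectral gap that is uniform in $m$. It persists for small $\tau$, uniformly in $m$, and the eigenfunction is the one obtained in $X_\infty$. Finally, $k^2=6d^2$ for $l=2$, so \eqref{ode} gives $f''''=24(1+dy)+O(d^2)$ after normalization. This implies \eqref{f}.
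\end{proof}

\begin{lemma}\label{Ladm}
For small $d$ and $0<\tau<\tau_0(d)$, with $\tau_0$ reduced if necessary, $U$ satisfies {\rm(H1)--(H3)}.
\end{lemma}

\begin{proof}
The flow $U$ is analytic on $\overline D$. The proof has two parts.

\smallskip\noindent{\bf The meridional period.}
By Remark \ref{Ropen} and \eqref{f}, it suffices to check (H1) and (H2) for $d=0$ and $\psi=f_0g$. The only critical point is $(0,1/\sqrt3)$, and it is nondegenerate. The period is the derivative of the enclosed area with respect to $I$. So it is the multiplicative convolution of the distribution densities of $f_0$ and $g$.

The set $\{f_0>p\}$ has length $2(1-\sqrt p)^{1/2}$. The set $\{g>\cos(3a)\max g\}$ has length $2\sin a$, for $0\le a\le\pi/6$. On the orbit $\psi=e^{-s}\max\psi$, the period is therefore a constant times
\[
\int_0^1\frac{R_1(sv)\,R_2(s(1-v))}{\sqrt{v(1-v)}}\,dv,\qquad R_1(t)^2=\frac{te^t}{1-e^{-t/2}},\qquad R_2(t)^2=\frac{t\cos^2a}{1-e^{-2t}},
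\]
where $\cos3a=e^{-t}$. Clearly $R_1'>0$ on $[0,\infty)$. Also
\[
(\log R_2^2)'=\frac1t-\frac2{e^{2t}-1}-\frac{2\tan a}{3\tan3a}\ge\frac1{1+t}-\frac23e^{-t}>0,
\]
because $\tan a\le\sin3a$ on $[0,\pi/6]$. Hence $\Omega'<0$ throughout the cell, including at $I=0$.

\smallskip\noindent{\bf The azimuthal drift.}
For fixed $d$, as $\tau\to0$, we have $\psi\to fg$ and $w/\tau\to w_1$ in $C^\infty$. Condition (H3) is unchanged when $w$ is multiplied by a nonzero constant. Since $\Omega>0>\Omega'$, it suffices to show that $W_1=\av{w_1}$ satisfies $W_1(0)>0$ and $W_1'(0)>0$.

The azimuthal component of the momentum balance is
\[
\bigl(\partial_r^2+r^{-2}(1-\mu^2)\partial_\mu^2\bigr)\bigl(r^2(1-\mu^2)w_1\bigr)=-\mu\,\partial_r\psi-r^{-1}(1-\mu^2)\partial_\mu\psi .
\]
Its solution is $w_1=r^{-2}(v_0(r)+v_2(r)\mu^2)$, where $v_0,v_2$ vanish on the walls and
\[
\partial_r^2v_2-12r^{-2}v_2=-\partial_rf+3f/r,\qquad\partial_r^2v_0-2r^{-2}(v_0-v_2)=-f/r .
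\]
Since $\dot r=-r^{-2}f\,(1-3\mu^2)$, the product of $1-3\mu^2$ with any function of $r$ has average zero. Thus $W_1=\av{v/r^2}$ with $v=v_0+v_2/3$. We have $v_0,v_2=O(d)$, and hence $\partial_y^2v=-\frac d3\partial_yf+O(d^3)$. By \eqref{f},
\[
v=\frac d3\,(j_0+dj_1)+O(d^3),\qquad j_0=\frac{-7y+10y^3-3y^5}{15},\qquad j_1=\frac{(1-y^2)^3}{30}.
\]

By the Morse lemma with a parameter, near $y=0$ there is a change of variable
\[
y=\tilde y+d\,e(\tilde y)+O(d^2),\qquad e(y)=-\frac{yf_0}{5f_0'}=\frac{1-y^2}{20},
\]
for which $f(y)=(\max f)f_0(\tilde y)$. The orbits are symmetric in $\tilde y$. The element of time along an orbit is proportional to $r^2|\mathrm dy|/(f|g'|)$, and
\[
v\,\mathrm dy=\frac d3\Bigl(j_0+d\bigl(j_1+(ej_0)'\bigr)+O(d^2)\Bigr)\mathrm d\tilde y .
\]
The odd function $j_0$ contributes nothing to the average. Since $(ej_0)'=(-7+51y^2-65y^4+21y^6)/300$, we obtain, in $C^1$ near $I=0$,
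\[
W_1=\frac{d^2}{900}\av{3+21y^2-35y^4+11y^6}_0+O(d^3).
\]
Here $\av\cdot_0$ is the average for $d=0$ and $\psi=f_0g$. We have $\av{y^2}_0=cI+O(I^2)$ with $c>0$, and the higher powers have average $O(I^2)$. Thus $W_1(0)>0$ and $W_1'(0)>0$ for small $d$.
\end{proof}

We now fix $d$, $\tau$ and $\Prn$. We look for rotating waves with angular velocity $\eta c$, in the form
\begin{equation}\label{scale}
u=\eta v,\qquad\theta=\eta\vartheta,\qquad B=\sqrt\eta\,b .
\end{equation}
Equations \eqref{mom}--\eqref{ind} become
\begin{align}
v&=M_\tau\bigl[\Ra\,\vartheta x+(\nabla\times b)\times b-\eta\Prn^{-1}(v\cdot\nabla v-c[Z,v])\bigr],\label{r1}\\
\vartheta&=(-\Delta_N)^{-1}\bigl(v\cdot x-\eta(v-cZ)\cdot\nabla\vartheta\bigr),\label{r2}\\
0&=-c[Z,b]-\Delta b+[v,b],\label{r3}
\end{align}
where \eqref{r3} is understood in the dual of $\V_0$, as in \eqref{weak}. We take $\vartheta\in X_m$, and $v\in H^1_0$ divergence-free with the same symmetries. We take $b$ in the space $\mathcal B_m$ of real even fields in $\V_0$ that change sign under rotation through $\pi/m$. The equations respect these symmetries.

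\begin{lemma}\label{Lslave}
Let $m\ge2$, $a_*>0$ and $c_*\in\R$. For $(a,c,b,\eta)$ near $(a_*,c_*,0,0)$ in $\R^2\times\mathcal B_m\times\R$, equations \eqref{r1}, \eqref{r2} and $\int\vartheta\Theta=a\int\Theta^2$ have a locally unique solution $(v,\vartheta,\Ra)$. It is analytic in $(a,c,b,\eta)$, it commutes with rotations about $e_3$, and
\[
\|v-aU\|_{H^1}+\|\vartheta-a\Theta\|_{H^1}+|\Ra-\Ra_c|\le C\bigl(|\eta|+\|b\|_{H^1}^2\bigr).
\]
\end{lemma}

\begin{proof}
The quadratic terms are bounded from $H^1\times H^1$ to $L^{3/2}(D)$, which embeds in the dual of $H^1$. By \eqref{smooth}, the equations therefore define an analytic map on $H^1$. At $b=0$ and $\eta=0$ they are solved by $(aU,a\Theta,\Ra_c)$. After elimination of $v$, the derivative with respect to the unknowns is
\[
(\dot\vartheta,\dot R)\longmapsto\Bigl((1-\Ra_c\mathcal K_\tau)\dot\vartheta-a_*\Ra_c^{-1}\dot R\,\Theta,\ \int\dot\vartheta\,\Theta\Bigr).
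\]
This is an isomorphism by Lemma \ref{Lonset}, and the implicit function theorem applies. Equivariance follows from uniqueness.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T2}}]
Apply Lemma \ref{Lslave} with $a=1$, $c=0$, $b=0$, and with $\epsilon$ in place of $\eta$. Then $(u_\epsilon,\theta_\epsilon)=\epsilon(v,\vartheta)$ is a steady solution with $B=0$, whatever the magnetic diffusivity. It is axisymmetric by equivariance. Iterating \eqref{smooth} shows that $v\to U$ in $C^\infty(\overline D)$ as $\epsilon\to0$, and $v$ is analytic on $\overline D$. By Lemma \ref{Ladm} and Remark \ref{Ropen}, $v$ satisfies (H1)--(H3) for small $\epsilon>0$, and so does $u_\epsilon$. Theorem \ref{T3} completes the proof.
\end{proof}

\section{Self-sustained fields when $B\ne0$}

It remains to solve \eqref{r3}. We do not know whether the marginal magnetic eigenvalue is simple, so we use a degree argument of the kind developed for Hopf bifurcation in \cite{AY,Iz}.

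Let $T_{a,m}$ be the operator $b\mapsto\Delta b-a[U,b]$, defined by \eqref{weak} on the even fields in $\V_0$ with wave number $m\ge2$. It is sectorial, has compact resolvent, and is analytic in $a$. Put
\[
a_m=\inf\{a>0:\ T_{a,m}\text{ has an eigenvalue with positive real part}\}.
\]
Fields with wave number $m$ satisfy $\|\nabla b\|^2\ge c(m-1)^2\|b\|^2_{L^2(D)}$. By the energy identity, all eigenvalues have negative real part when $a<c'(m-1)^2$. On the other hand, Theorem \ref{T3} for the flow $U$, with $\eta=1/a$, shows that some $a_m$ is finite. We can therefore fix $m\ge2$ for which $a_*=a_m>0$ is smallest.

\begin{lemma}\label{Lcross}
For each $k\ge2$, the operator $T_{a,k}$ has no purely imaginary eigenvalue when $a\ne a_*$ is sufficiently close to $a_*$.
\end{lemma}

\begin{proof}
Suppose otherwise, and let $a_0\in(0,a_*]$ be the least accumulation point of the set of $a\geq0$ that admit such an eigenvalue. The real part of a Puiseux branch is a convergent series in a root of $|a-a_0|$. So some branch at $a_0$ is purely imaginary on a one-sided neighbourhood of $a_0$. By minimality this is the side $a>a_0$, and all coefficients of the series in powers of $a-a_0$ are then imaginary.

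If all the exponents were integers, the branch would also be imaginary for $a<a_0$, contrary to minimality. Let $i\beta_0(a-a_0)^p$ be the first nonzero term with $p\notin\mathbb Z$. The continuations to $a<a_0$ through the upper and lower half planes are eigenvalues with real parts
\[
\mp\beta_0\sin(\pi p)\,|a-a_0|^p+o(|a-a_0|^p).
\]
One of these is positive. This contradicts $a_0\le a_*\le a_k$.
\end{proof}

By this lemma and the definition of $a_*$, the operator $T_{a_*,m}$ has an imaginary eigenvalue $-imc_*$ near which at least one eigenvalue enters the right half plane as $a$ increases through $a_*$. For $j\ge1$, let $n_j\ge0$ be the number of eigenvalues of $T_{a,jm}$ near $-ijmc_*$ that have positive real part when $a$ is slightly larger than $a_*$. Then $n_1\ge1$. For $a$ slightly smaller than $a_*$, all these eigenvalues have negative real part.

\begin{proof}[{\bf Proof of Theorem \ref{T1}}]
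We substitute the solution of Lemma \ref{Lslave} into \eqref{r3}. This gives an equation in $\mathcal B_m$ that is equivariant under rotations:
\begin{equation}\label{red}
-c[Z,b]-\Delta b+a[U,b]=O\bigl((\eta+\|b\|_{H^1}^2)\|b\|_{H^1}\bigr).
\end{equation}
The map $b\mapsto[Z,b]$ is bounded from $\V_0$ to $L^2(\R^3)$, since $b$ is harmonic outside $D$. So the left side is a Fredholm operator of index zero from $\mathcal B_m$ to its dual.

Fields in $\mathcal B_m$ contain only the wave numbers $\pm jm$ with $j$ odd. At $(a_*,c_*)$, the kernel and the cokernel can thus both be identified with $\C^N=\bigoplus_jE_j$, where $E_j=\ker(T_{a_*,jm}+ijmc_*)$ and $j\geq1$ is odd. Rotations induce a circle action with weight $j$ on $E_j$. The equivariant Lyapunov--Schmidt reduction turns \eqref{red} into
\[
\mathcal F(z,a,c):=A(a,c)z+O\bigl((\eta+|z|^2)|z|\bigr)=0,\qquad z\in\C^N,
\]
where $A=\bigoplus_jA_j$ is complex linear, and $\|b\|_{L^2}$ and $\|b\|_{H^1}$ are comparable to $|z|$.

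Up to a nonvanishing factor, $\det A_j$ is the product of $-ijmc-\lambda$ over the eigenvalues $\lambda$ of $T_{a,jm}$ near $-ijmc_*$. By Lemma \ref{Lcross}, $A$ is invertible on the boundary of a small disc $\mathbb D$ about $(a_*,c_*)$. By the argument principle, $\det A_j$ has winding number $n_j$ on $\partial\mathbb D$, for one orientation that is the same for all $j$. Let $\zeta$ be a complex coordinate on $\mathbb D$ with that orientation. For small $\eta$ and $|z|=\delta$, the error term in $\mathcal F$ is smaller than $|Az|$ on $\partial\mathbb D$.

Let $j_1,\dots,j_N$ be the weights of the coordinates of $\C^N$. Substitute $z_i=\delta t_i^{j_i}$, where $\sum|t_i|^{2j_i}=1$. By equivariance, $\mathcal F$ becomes a section of the bundle $\bigoplus_i\mathcal O(j_i)$ over $\mathbb{CP}^{N-1}\times\mathbb D$. The rank of the bundle equals the dimension of the base. Loops of invertible complex matrices are classified by the winding number of the determinant. So on the boundary our section is homotopic, through nonvanishing sections, to
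\[
\bigl(q_1(\zeta)t_1^{j_1},\dots,q_N(\zeta)t_N^{j_N}\bigr),
\]
where the $q_i$ are polynomials whose roots are simple, all distinct and inside $\mathbb D$, and $\sum\deg q_i=\sum n_j\ge1$.

This model section vanishes exactly where only one $t_i$ is nonzero and $q_i(\zeta)=0$. Such a zero has multiplicity $\prod_{k\ne i}j_k$. The relative Euler number is therefore
\[
\sum_i\deg q_i\prod_{k\ne i}j_k>0 .
\]
Hence $\mathcal F$ has a zero with $|z|=\delta$ and $(a,c)\in\mathbb D$, for all small $\eta>0$ and $\delta>0$.

Through Lemma \ref{Lslave} and \eqref{scale}, this zero gives a rotating wave solution of \eqref{mom}--\eqref{bc} that satisfies \eqref{size} and $|\Ra-\Ra_c|\le C(\eta+\delta^2)$. Interior elliptic regularity shows that it is smooth in $D$. This completes the proof of Theorem \ref{T1}.
\end{proof}

\end{document}
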